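\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{\bf Galois conjugates and integral structures for the discrete series of sofic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a totally disconnected locally compact group which is sofic. We prove that every discrete series representation of $G$ is defined over the ring of integers of a number field, and that all its Galois conjugates are discrete series of the same formal degree. Each twist by a continuous finite-dimensional $p$-adic representation carries a nonzero invariant seminorm. No algebraic structure on $G$ is assumed, and $G$ need not have a lattice. As an application, square-integrable modules over the Hecke algebra of any crystallographic Coxeter group, at a prime power parameter, have rational formal degrees.
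\footnote{{\it 2020 Mathematics Subject Classification}: 22D10, 22E50, 20C08, 20G44.}
\end{abstract}

\section{Introduction}

Square-integrability is an archimedean condition, but for a semisimple group $G$ over a $p$-adic field it has strong arithmetic consequences. Let $V$ be a discrete series representation of $G$. Then $V$ has a model over the ring of integers of a number field; see Herzig, Kozio{\l} and Vign\'eras [HKV]. Its conjugate $V^\sigma=\C\otimes_{\sigma,\C}V$ under any $\sigma\in\Aut(\C)$ is again a discrete series. This theorem of Clozel is proved by Kazhdan, Solleveld and Varshavsky in [KSV, Theorem 3.6], and they transfer it to positive characteristic by the method of close fields. Finally, Sorensen [So] showed that the twist of $V$ by an irreducible algebraic representation has an invariant $p$-adic norm.

All three proofs use limit multiplicities to find $V$ among the functions on a compact quotient. There are local proofs of Galois stability in special cases, for example in [Da], and these depend on the classification of representations. Both methods are tied to reductive groups. The statements, however, make sense for any unimodular totally disconnected group.

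\medskip

\noindent {\bf Question}. {\it For which totally disconnected locally compact groups is the discrete series algebraic, integral, and stable under $\Aut(\C)$?}

\medskip

\noindent We show that it suffices for $G$ to be {\it sofic}, in the sense of Bowen and Burton [BB]. They prove that sofic groups are unimodular, that unimodular amenable groups are sofic, and that a group is sofic as soon as it has a sofic lattice. This lattice need not be cocompact. Examples include the automorphism group of a regular tree, and complete Kac--Moody groups over sufficiently large finite fields.

Throughout, $G$ is second countable, totally disconnected, locally compact and unimodular. By a {\it discrete series} we mean the space $V$ of smooth vectors in an irreducible closed subrepresentation of $L^2(G)$. We write $d(V)$ for its formal degree.

\medskip

\noindent {\bf Theorem A}. {\it Suppose $G$ is sofic, and let $V$ be a discrete series of $G$.
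\begin{enumerate}
\item[(1)] $V$ has a model $V_E$ over a number field $E\subset\C$.
\item[(2)] For every $\sigma\in\Aut(\C)$, the conjugate $V^\sigma$ is a discrete series, and $d(V^\sigma)=d(V)$.
\item[(3)] $V_E$ is spanned by a $G$-stable $\cO_E$-submodule $L$ such that $L^K$ is finitely generated for every compact open subgroup $K$.
\end{enumerate}}

\noindent Integrality survives twisting by a finite-dimensional representation, even an unbounded one.

\medskip

\noindent {\bf Theorem B}. {\it Keep the notation of Theorem A. Let $F/\Q_p$ be a finite extension, with an embedding $E\hookrightarrow F$, and let $\xi\neq0$ be a continuous finite-dimensional representation of $G$ over $F$. Then $\xi\otimes_EV_E$ has a nonzero $G$-invariant non-archimedean seminorm. This is a norm if the restriction of $\xi$ to every open subgroup is absolutely irreducible.}

\medskip

\noindent For semisimple $p$-adic groups we recover the results quoted above, without limit multiplicities.

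Theorem A also applies to Hecke algebras. Let $W$ be a finitely generated Coxeter group whose Coxeter matrix has off-diagonal entries in $\{2,3,4,6,\infty\}$. Let $\cH_q(W)$ be its complex Hecke algebra, with basis $T_w$ and quadratic relations $(T_s-q)(T_s+1)=0$. A simple module $\rho$ of finite dimension $m$ is {\it square-integrable} if $\sum_wq^{-l(w)}\|\rho(T_w)\|^2<\infty$. Its formal degree is then given by
\begin{equation}\label{fd}
\frac{m^2}{d(\rho)}=\sum_{w\in W}q^{-l(w)}\tr\big(\rho(T_w)\rho(T_{w^{-1}})\big).
\end{equation}
For affine $W$ there is an extensive theory of these numbers; see [Op]. The next result includes the indefinite types.

\medskip

\noindent {\bf Theorem C}. {\it Let $q$ be a prime power, and let $\rho$ be a square-integrable simple $\cH_q(W)$-module. Then $\rho$ is defined over the ring of integers of a number field, all its Galois conjugates are square-integrable, and $d(\rho)\in\Q$.}

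\medskip

\noindent Rationality of formal degrees fails in the generality of Theorem A. We end the paper with an example in which $d(V)\vol(K)$ is any prescribed real number between $0$ and $1$.

\medskip

\noindent Here is an outline of the proofs. We regard $V$ as the common kernel of a family of Hecke operators on $\ell^2(G/K)$. Soficity provides finite graphs on which finitely many of these operators can be imitated at most vertices. On such graphs the common kernel has positive density. Integrality of determinants then gives (1) and (2). The two approximation lemmas used here are known in other settings: the first goes back to L\"uck [Lu], see also [DLMSY] and [ES], and the second is due to Thom [Th], see also [ATV]. We include their short proofs.

Since $V$ itself need not occur on the finite graphs, we cannot obtain a norm by restricting a supremum norm. Instead we choose a $p$-adically largest minor of a basis of the kernel. This produces so many solutions, with maxima at distinct coordinates, that one of them attains its maximum where the graph looks like $G/K$. A compactness argument turns these solutions into a bounded linear form on $V$. To accommodate $\xi$ we pass to an $\ell$-adic tower of coverings. The use of analytic towers to compare twisted and untwisted ranks follows Boschheidgen and Jaikin-Zapirain [BJ].

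\medskip

\noindent We do not answer the Question for non-sofic groups, and we do not know whether Theorem A can fail for them. The determinant estimates on which our proof rests are known to fail for some discrete groups [OA].

\section{Hecke operators on finite models}

\subsection{Notation}

Fix a compact open subgroup $K\subset G$. For a subring $R\subset\C$, let $\cH_R=\cH_R(K)$ be the convolution ring of compactly supported $K$-biinvariant functions $t:G\to R$. It acts on the $K$-fixed vectors of a smooth representation, and on functions on $G/K$, by
$$
tv=\sum_{h\in G/K}t(h)\,hv,\qquad (tf)(g)=\sum_{h\in G/K}t(h)f(gh).
$$
On $\ell^2(G/K)$ the operator $t$ is bounded and commutes with left translations. Its adjoint is $t^*(g)=\overline{t(g^{-1})}$. Let $e\in\ell^2(G/K)$ be the indicator function of the trivial coset.

\begin{df}
For $I\subset\cH_\C$, let $\cK(I)$ be the common kernel of $I$ in $\ell^2(G/K)$. We put $\delta(I)=\|Pe\|^2$, where $P$ is the orthogonal projection onto $\cK(I)$.
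\end{df}

\subsection{Finite models}

Let $S\subset G$ be a compact open subset with $K\subset S=S^{-1}=KSK$.

\begin{df}
An $S$-graph is a nonempty finite set $Y$ with a reflexive symmetric relation $\sim$ and labels $c(y,z)\in S$, for $y\sim z$. We require that $c(y,y)=1$, that $c(z,y)=c(y,z)^{-1}$, and that for fixed $y$ the cosets $c(y,z)K$ are distinct.

A vertex $y$ is $r$-regular if there is an injection $\phi:S^r/K\to Y$ with $\phi(K)=y$, and there are representatives $g_x\in x$ with $g_K=1$, having the following property. For each $x\in S^{r-1}/K$, the neighbours of $\phi(x)$ are exactly the $\phi(x')$ with $x'\subset g_xS$, and
$$
c(\phi(x),\phi(x'))=g_x^{-1}g_{x'}.
$$
\end{df}

\noindent We recall what we need from the definition of soficity in [BB]. Given a compact open set $U\ni 1$ and $\epsilon>0$, there is a space $M$ of finite positive volume with a partial right action of $G$. It satisfies $(a.g).g^{-1}=a$ whenever $a.g$ is defined. Moreover, there is a subset $M[U]$ of volume at least $(1-\epsilon)\vol(M)$ such that, for $a\in M[U]$,
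\begin{itemize}
\item $g\mapsto a.g$ is a volume-preserving homeomorphism from $U$ onto an open subset of $M$, with $a.1=a$;
\item $(a.g).h$ is defined and equals $a.gh$ whenever $g,h,gh\in U$.
\end{itemize}

\begin{lem}\label{models}
Suppose $G$ is sofic. For every $r\geq1$ there are $S$-graphs in which the proportion of $r$-regular vertices is arbitrarily close to $1$.
\end{lem}

\noindent {\it Proof}. Normalize $\vol(K)=1$, and take $M$ as above for $U=S^r$. A {\it cell} is a set $a.K$ with $a\in M[U]$.

Let $a,b\in M[U]$ and $g\in U$, and suppose $a.gK$ meets $b.K$. Say $a.gk=b.k'$. Then $b=a.gkk'^{-1}$, and hence $b.K=a.gK$. In particular, distinct cells are disjoint. They have volume one and cover $M[U]$. So they form a finite set $Y$ with $|Y|\geq(1-\epsilon)\vol(M)$.

For each $y\in Y$ choose $a_y\in M[U]$ with $y=a_y.K$. If $a_z=a_y.s$ with $s\in S$, declare $y\sim z$ and $c(y,z)=s$. By the previous paragraph this is an $S$-graph.

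Suppose that $a_y.x$ meets $M[U]$ for every $x\in U/K$. Then $a_y.x$ is a cell $\phi(x)$, and $a_{\phi(x)}=a_y.g_x$ for a unique $g_x\in x$. For $x\in S^{r-1}/K$ and $s\in S$ we have $a_{\phi(x)}.s=a_y.g_xs$. Thus $y$ is $r$-regular.

It remains to count the other vertices. Let $h_1,\ldots,h_N$ represent $U/K$, and put $K_0=K\cap\bigcap_ih_iKh_i^{-1}$. If $a_y.h_iK$ misses $M[U]$, then so does its subset $(a_y.K_0).h_i$. For fixed $i$ these subsets are disjoint as $y$ varies, and each has volume $\vol(K_0)$. Hence at most $N\epsilon\vol(M)/\vol(K_0)$ vertices fail to be $r$-regular. Now let $\epsilon\to0$. $\square$

\medskip

\noindent A sequence of $S$-graphs $Y_n$ is {\it approximating} if, for every $r$, the proportion of $r$-regular vertices tends to $1$. To $t\in\cH_\C$ supported in $S$ we attach the $Y\times Y$ matrix $t_Y$, with entries $t(c(y,z))$ for $y\sim z$ and zero elsewhere. It has at most $|S/K|$ nonzero entries in each row and column, and $(t^*)_Y=(t_Y)^*$.

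Let $t_1,\ldots,t_r$ be supported in $S$. At an $r$-regular vertex, the diagonal entry of $t_{1,Y}\cdots t_{r,Y}$ is $\langle t_1\cdots t_re,e\rangle$. Along an approximating sequence we therefore have
\begin{equation}\label{mom}
\frac{1}{|Y_n|}\tr(t_{1,Y_n}\cdots t_{r,Y_n})\longrightarrow\langle t_1\cdots t_re,e\rangle.
\end{equation}

\subsection{Two approximation lemmas}

\begin{lem}\label{luck}
Let $E\subset\C$ be a number field, and let $I\subset\cH_E$ be a finite set of functions supported in $S$. For every approximating sequence,
$$
\frac{1}{|Y_n|}\dim\bigcap_{t\in I}\ker t_{Y_n}\longrightarrow\delta(I).
$$
\end{lem}

\noindent {\it Proof}. We may assume that $E/\Q$ is Galois and that $I\subset\cH_{\cO_E}$. Put
$$
D=\sum_{t\in I}t^*t,\qquad D_n=\sum_{t\in I}t_{Y_n}^*t_{Y_n}.
$$
Let $\nu$ be the spectral measure of $D$ at $e$, and let $\nu_n$ be the normalized counting measure on the eigenvalues of $D_n$. There is a $C\geq1$ which bounds the eigenvalues of all the $D_n$ and of all their Galois conjugates. By (\ref{mom}), $\nu_n\to\nu$ weakly.

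The product of the nonzero eigenvalues of $D_n$ is a nonzero element of $\cO_E$. Each of its conjugates has absolute value at most $C^{|Y_n|}$. So the product itself is at least $C^{-([E:\Q]-1)|Y_n|}$. It follows that, for $0<\epsilon<1$,
$$
\nu_n((0,\epsilon))\leq\frac{[E:\Q]\log C}{\log(1/\epsilon)}.
$$
Weak convergence gives
$$
\limsup\nu_n(\{0\})\leq\nu(\{0\})\leq\liminf\nu_n([0,\epsilon)).
$$
Letting $\epsilon\to0$, we find that $\nu_n(\{0\})\to\nu(\{0\})=\delta(I)$. $\square$

\begin{cor}\label{gal}
Suppose $G$ is sofic. Then $\delta(\sigma I)=\delta(I)$ for every subset $I\subset\cH_E$ and every $\sigma\in\Aut(\C)$.
\end{cor}

\noindent {\it Proof}. For finite $I$ this follows from Lemmas \ref{models} and \ref{luck}, because $\sigma$ preserves ranks of finite matrices. In general, $\delta(I)$ is the infimum of $\delta(I')$ over the finite subsets $I'\subset I$. $\square$

\begin{lem}\label{thom}
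Suppose $G$ is sofic. Let $t=t^*\in\cH_\Z$, and let $\lambda$ be a real number with $\alpha=\delta(\{t-\lambda\})>0$. Then $\lambda$ is an algebraic integer of degree at most $2/\alpha$.
\end{lem}

\noindent {\it Proof}. Take $S$ containing the support of $t$, and an approximating sequence $Y_n$. Let $\nu_n$ be the normalized counting measure on the eigenvalues $\lambda_i$ of $t_{Y_n}$. They lie in a fixed interval $[-C,C]$, with $C\geq1$. The product of $\lambda_i-\lambda_j$, over all ordered pairs with $\lambda_i\neq\lambda_j$, is a nonzero rational integer. Hence, for $\epsilon<1/2$,
$$
(\nu_n\otimes\nu_n)\{(x,y):0<|x-y|<2\epsilon\}\leq\frac{\log(2C)}{\log(1/(2\epsilon))}.
$$
Take $\epsilon$ so small that the right side is at most $\alpha^2/8$. Let $\beta_n$ be the mass which $\nu_n$ gives to $J=(\lambda-\epsilon,\lambda+\epsilon)$, and let $\gamma_n$ be the largest mass of a point of $J$. Then
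$$
\beta_n^2\leq\gamma_n\beta_n+\alpha^2/8.
$$
By (\ref{mom}) we have $\beta_n\geq3\alpha/4$ for large $n$, and therefore $\gamma_n>\alpha/2$.

Conjugate eigenvalues of $t_{Y_n}$ have equal multiplicities. So $J$ contains an algebraic integer of degree at most $2/\alpha$ with all its conjugates in $[-C,C]$. There are only finitely many such numbers, and $\epsilon$ is arbitrarily small. Thus $\lambda$ is one of them. $\square$

\section{Galois conjugates of discrete series}

\subsection{Discrete series as kernels}

Soficity is not assumed in this subsection. We use the standard bijection $V\mapsto V^K$ between irreducible smooth representations with $V^K\neq0$ and simple $\cH_\C$-modules.

Let $V$ be a discrete series, with Hilbert completion $\widehat V$. For $v\in V^K$ and $u\in\widehat V$, put $f_{v,u}(g)=\langle gv,u\rangle$. The orthogonality relations [Di, 14.3] say that, in $\ell^2(G/K)$,
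\begin{equation}\label{schur}
\langle f_{v,u},f_{v',u'}\rangle=\frac{\langle v,v'\rangle\,\overline{\langle u,u'\rangle}}{d(V)\vol(K)}.
\end{equation}
For fixed $v\neq0$ the functions $f_{v,u}$ form a closed subspace. The projection of $e$ onto it has squared length
\begin{equation}\label{mass}
\sup_{u\neq 0}\frac{|f_{v,u}(1)|^2}{\|f_{v,u}\|^2}=d(V)\vol(K).
\end{equation}
Orthogonal vectors $v$ give orthogonal subspaces, so $\dim V^K\cdot d(V)\vol(K)\leq1$. In particular $V$ is admissible, and it is irreducible as a smooth representation.

\begin{lem}\label{ker}
Let $V$ be an irreducible smooth representation with $0<\dim V^K<\infty$. Let $I\subset\cH_\C$ be the annihilator of a nonzero $v\in V^K$. Then $V$ is a discrete series if and only if $\cK(I)\neq0$. In that case $\delta(I)=d(V)\vol(K)$.
\end{lem}

\noindent {\it Proof}. A left $K$-invariant $f\in\cK(I)$ is determined by the linear form $t\mapsto(tf)(1)$ on $\cH_\C/I\simeq V^K$. Hence $\dim\cK(I)^K\leq\dim V^K$. Note also that every nonzero closed $G$-stable subspace of $\ell^2(G/K)$ has a nonzero $K$-fixed vector, namely the projection of $e$.

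Suppose $V$ is a discrete series. Since $tf_{v,u}=f_{tv,u}$, the functions $f_{v,u}$ form a closed $G$-stable subspace of $\cK(I)$. Its $K$-invariants have dimension $\dim V^K$. Its orthogonal complement in $\cK(I)$ therefore has no $K$-fixed vector, and is zero. The formula for $\delta(I)$ is now (\ref{mass}).

Conversely, suppose $\cK(I)\neq0$. Choose a nonzero closed $G$-stable subspace $\cK_0$ with $\dim\cK_0^K$ minimal. It is irreducible. Let $\kappa$ be the projection of $e$ onto $\cK_0$. For $f\in\cK_0$ and $t\in I$,
$$
0=(tf)(1)=\Big\langle f,\sum_{h\in G/K}\overline{t(h)}\,h\kappa\Big\rangle.
$$
So $I$ annihilates $\kappa$ in the complex conjugate representation $\overline{\cK_0}$. The smooth part of $\overline{\cK_0}$ is thus a discrete series whose $K$-invariants are isomorphic to $\cH_\C/I\simeq V^K$. It is therefore isomorphic to $V$. $\square$

\subsection{The field of definition}

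From here until the end of Section 4, $G$ is sofic and $V$ is a discrete series.

\begin{thm}\label{field}
$V$ has a model $V_E$ over a number field $E\subset\C$.
\end{thm}

\noindent {\it Proof}. Choose $K$ with $V^K\neq0$. Let $t=t^*\in\cH_\Z$, and let $\lambda$ be an eigenvalue of $t$ on $V^K$. By Lemma \ref{ker}, $\delta(\{t-\lambda\})\geq d(V)\vol(K)$. By Lemma \ref{thom}, $\lambda$ is algebraic, of degree bounded independently of $t$.

For arbitrary $t\in\cH_\Z$, apply this to $t+t^*$ and $(t-t^*)^2$. We see that $\tr(t|V^K)$ is algebraic of bounded degree. The traces of the elements of $\cH_\Q$ thus form a $\Q$-vector space of algebraic numbers of bounded degree. By the primitive element theorem, they generate a number field $E_0$.

By Burnside's theorem, the image of $\cH_\Q$ contains a basis of $\End(V^K)$. The trace form is nondegenerate, so the whole image lies in the $E_0$-span of this basis. Thus the image of $\cH_{E_0}$ is a central simple $E_0$-form of $\End(V^K)$. Over a splitting field $E$, finite over $E_0$, we get an $\cH_E$-stable $E$-form $V_0$ of $V^K$.

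Put $V_E=E[G]V_0\subset V$, and let $e_K$ denote averaging over $K$. Then $e_KV_E=V_0$. The map $V_E\otimes_E\C\to V$ is surjective by irreducibility. Suppose that $\sum c_jx_j=0$, with $x_j\in V_E$ and with $c_j\in\C$ linearly independent over $E$. Applying $e_Kg$, we get $e_Kgx_j=0$ for all $g$ and $j$. So $x_j$ generates a subrepresentation of $V$ without nonzero $K$-fixed vectors, and $x_j=0$. $\square$

\subsection{Conjugation}

\begin{thm}\label{conj}
For $\sigma\in\Aut(\C)$, the representation $V^\sigma$ is a discrete series, and $d(V^\sigma)=d(V)$.
\end{thm}

\noindent {\it Proof}. Take $0\neq v\in V_E^K$, and let $I$ be its annihilator in $\cH_E$. The annihilator of $v$ in $\cH_\C$ is spanned by $I$. That of $1\otimes v\in V^\sigma$ is spanned by $\sigma I$. By Corollary \ref{gal} and Lemma \ref{ker},
$$
\delta(\sigma I)=\delta(I)=d(V)\vol(K)>0.
$$
Now apply Lemma \ref{ker} to $V^\sigma$. $\square$

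\medskip

\noindent {\it Remark}. The field $E_0$ is the field of rationality of $V$. All conjugates of $V$ are unitary, so $\sigma(\overline{a})=\overline{\sigma(a)}$ for $a=\tr(t|V^K)$ with $t\in\cH_\Q$. Hence $E_0$ is totally real or CM. Matrix coefficients of distinct conjugates are orthogonal, so (\ref{mass}) also gives
$$
[E_0:\Q]\cdot\dim V^K\cdot d(V)\vol(K)\leq1.
$$

\section{Invariant norms and lattices}

\subsection{Twisted operators}

Let $E\hookrightarrow F$ and $\xi$ be as in Theorem B. Let $\eta$ be the dual of $\xi$, acting on $F^N$. Given $t\in\cH_E$ supported in $S$, and an $S$-graph $Y$, define an operator on functions $\varphi:Y\to F^N$ by
$$
(t_Y^\eta\varphi)(y)=\sum_{z\sim y}t(c(y,z))\,\eta(c(y,z))\,\varphi(z).
$$
Its entries may be transcendental, and they vary with $Y$, so Lemma \ref{luck} does not apply to it. We will use two known results instead.

\begin{itemize}
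\item (Cassels [Ca].) A finitely generated integral domain of characteristic zero embeds in $\Z_\ell$ for infinitely many primes $\ell$.
\item (Harris [Ha], see also [BLLS].) Let $\ell$ be odd, and let $\Delta_n$ be the kernel of reduction modulo $\ell^n$ in $\GL_N(\Z_\ell)$. If $\mathcal M$ is a finitely generated $\Z_\ell[[\Delta_1]]$-module, then
$$
\frac{\dim\Hom_{\Delta_n}(\mathcal M,\Q_\ell)}{[\Delta_1:\Delta_n]}\longrightarrow\operatorname{rank}\mathcal M.
$$
\end{itemize}
Here $\Hom$ denotes continuous $\Z_\ell$-linear maps.

\begin{lem}\label{twist}
Let $I\subset\cH_E$ be a finite set of functions supported in $S$, with $\delta=\delta(I)>0$. There is an $S$-graph $Y$ such that
$$
\dim_F\bigcap_{t\in I}\ker t_Y^\eta>N\cdot\#\{y\in Y:\text{$y$ is not $2$-regular}\}.
$$
\end{lem}

\noindent {\it Proof}. By Lemma \ref{luck}, there are $r\geq2$ and $0<\epsilon<\delta/4$ with the following property. If at least $(1-\epsilon)|Y|$ vertices of an $S$-graph $Y$ are $r$-regular, then
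\begin{equation}\label{half}
\dim\bigcap_{t\in I}\ker t_Y\geq\frac{\delta}{2}|Y|.
\end{equation}
Fix such a graph $Y$, by Lemma \ref{models}. Let $A\subset F$ be the ring generated by the values of the $t\in I$ and the entries of the matrices $\eta(c(y,z))$. Embed $A$ in $\Z_\ell$, for some odd $\ell$. The rank of a matrix over $A$ is the same over $F$ as over $\Q_\ell$.

Put $\Delta=\GL_N(\Z_\ell)$ and $Y_n=Y\times(\Delta/\Delta_n)$. For $y\sim z$, join $(y,a)$ to $(z,a\eta(c(y,z)))$ by an edge with label $c(y,z)$. This makes $Y_n$ an $S$-graph. If $y$ is $r$-regular, then so is $(y,a)$. Indeed, each $g_x$ is a product of labels, and we may use the injection $x\mapsto(\phi(x),a\eta(g_x))$. Thus (\ref{half}) holds for every $Y_n$.

Let $\mathcal M$ be the left $\Z_\ell[[\Delta]]$-module with generators $m_y$, for $y\in Y$, and relations
$$
\sum_{z\sim y}t(c(y,z))\,[\eta(c(y,z))]\,m_z=0\qquad(y\in Y,\ t\in I).
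$$
Let $R$ be the trivial representation $\Q_\ell$ or the standard representation $\Q_\ell^N$ of $\Delta$. To $\psi\in\Hom_{\Delta_n}(\mathcal M,R)$ we attach the function
$$
\varphi(y,a)=a^{-1}\psi([a]m_y)
$$
on $Y_n$. This identifies $\Hom_{\Delta_n}(\mathcal M,R)$ with the common kernel, over $\Q_\ell$, of the $t_{Y_n}$ in the first case and of the $t_{Y_n}^\eta$ in the second.

Let $\mathcal M'=\mathcal M\otimes_{\Z_\ell}(\Z_\ell^N)^\vee$, with the diagonal action. Then
$$
\Hom_{\Delta_n}(\mathcal M,\Q_\ell^N)=\Hom_{\Delta_n}(\mathcal M',\Q_\ell).
$$
The ring $\Z_\ell[[\Delta_1]]$ is a local Noetherian domain of finite global dimension, so $\mathcal M$ has a finite free resolution over it. Tensoring with $(\Z_\ell^N)^\vee$ is exact, and takes a free module of rank one to a free module of rank $N$. Hence $\operatorname{rank}\mathcal M'=N\operatorname{rank}\mathcal M$. Harris's theorem and (\ref{half}) now give
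$$
\lim_n\frac{1}{|Y_n|}\dim\bigcap_{t\in I}\ker t_{Y_n}^\eta
=N\lim_n\frac{1}{|Y_n|}\dim\bigcap_{t\in I}\ker t_{Y_n}\geq\frac{N\delta}{2}.
$$
At most $\epsilon|Y_n|<\delta|Y_n|/4$ vertices of $Y_n$ fail to be $2$-regular. So $Y_n$ has the required property for large $n$. $\square$

\subsection{Bounded solutions}

Give $F^N$ the maximum norm, and assume $\eta(K)\subset\GL_N(\cO_F)$. This can be arranged by a choice of basis, because $\eta$ is continuous. We call $f:G\to F^N$ {\it $K$-equivariant} if $f(gk)=\eta(k)^{-1}f(g)$ for $k\in K$. For such $f$, and $t\in\cH_E(K)$, the function
$$
(t^\eta f)(g)=\sum_{h\in G/K}t(h)\,\eta(h)f(gh)
$$
is well defined, and is again $K$-equivariant.

\begin{lem}\label{pivot}
Let $I$ be as in Lemma \ref{twist}. There is a $K$-equivariant function $f$ such that $\|f(g)\|\leq\|f(1)\|=1$ for all $g\in G$, and such that $t^\eta f$ vanishes on $S$ for all $t\in I$.
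\end{lem}

\noindent {\it Proof}. Take $Y$ from Lemma \ref{twist}, and let $n$ be the dimension of the common kernel of the $t_Y^\eta$. Write a basis of this kernel as the rows of a matrix, with columns indexed by $Y\times\{1,\ldots,N\}$. Choose $n$ columns whose minor has the largest absolute value, and change the basis so that they form an identity matrix. By Cramer's rule, all entries now lie in $\cO_F$.

By the inequality in Lemma \ref{twist}, one of the chosen columns belongs to a $2$-regular vertex $y$. The corresponding row is a solution $\varphi$ with $\|\varphi(z)\|\leq\|\varphi(y)\|=1$ for all $z\in Y$. Take $\phi$ and $g_x$ as in the definition of regularity, and set
$$
f(g_xk)=\eta(k)^{-1}\varphi(\phi(x))\qquad(x\in S^2/K,\ k\in K).
$$
Extend $f$ by zero outside $S^2$. For $x\in S/K$, the labels $g_x^{-1}g_{x'}$ at $\phi(x)$ represent $S/K$. Hence
$$
(t^\eta f)(g_x)=(t_Y^\eta\varphi)(\phi(x))=0.
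$$
By equivariance, $t^\eta f$ vanishes on $S$. $\square$

\medskip

\noindent The relations which define $V$ are not all visible at one level $K$. The bound in Lemma \ref{pivot} does not depend on the level, and this lets us impose all of them.

\begin{thm}\label{form}
Let $0\neq v\in V_E^K$. There is an $E$-linear map $\Phi:V_E\to F^N$ such that
$$
\|\eta(g)^{-1}\Phi(gv)\|\leq\|\Phi(v)\|=1\qquad\text{for all $g\in G$.}
$$
\end{thm}

\noindent {\it Proof}. It suffices to find $f:G\to\cO_F^N$, with $\|f(1)\|=1$, such that
\begin{equation}\label{rel}
\sum_ic_i\,\eta(h_i)f(h_i)=0\quad\text{whenever}\quad\sum_ic_i\,h_iv=0.
\end{equation}
Here $c_i\in E$ and $h_i\in G$. Indeed, we may then define $\Phi(gv)=\eta(g)f(g)$.

The functions $f:G\to\cO_F^N$ with $\|f(1)\|=1$ form a compact space under pointwise convergence, and each condition in (\ref{rel}) is closed. So we need only satisfy finitely many of them, say those coming from relations $\sum_ic_{ij}h_{ij}v=0$ with $1\leq j\leq b$. Put
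$$
K'=K\cap\bigcap_{i,j}h_{ij}Kh_{ij}^{-1},
$$
and define
$$
t_0=1_K-[K:K']1_{K'},\qquad t_j=\sum_ic_{ij}1_{h_{ij}K}\quad(1\leq j\leq b).
$$
These functions lie in $\cH_E(K')$, and they annihilate $v$. By Lemma \ref{ker}, $\delta(\{t_0,\ldots,t_b\})>0$. Apply Lemma \ref{pivot} at level $K'$, with $S$ containing $K$ and all the $h_{ij}K$. Let $f$ be the resulting function.

The vanishing of $t_0^\eta f$ on $h_{ij}K$ says that $k\mapsto\eta(k)f(h_{ij}k)$ equals its own average over $K/K'$. So this function is constant on $K$. Consequently,
$$
0=(t_j^\eta f)(1)=[K:K']\sum_ic_{ij}\,\eta(h_{ij})f(h_{ij}),
$$
as required. $\square$

\subsection{Norms}

{\it Proof of Theorem B}. Define a linear form $\Lambda$ on $\xi\otimes_EV_E$ by $\Lambda(w\otimes u)=\langle\Phi(u),w\rangle$. It is nonzero, and
$$
\Lambda(g(w\otimes v))=\langle\eta(g)^{-1}\Phi(gv),w\rangle
$$
is a bounded function of $g$. The translates of the vectors $w\otimes v$ span $\xi\otimes_EV_E$. Hence
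$$
\|x\|=\sup_{g\in G}|\Lambda(gx)|
$$
is finite for every $x$. It is a nonzero invariant seminorm.

Now suppose that $\xi$ is absolutely irreducible on every open subgroup. We check that $\xi\otimes_EV_E$ is irreducible, following Prasad [Pr]. The kernel of the seminorm is then zero. First, $F\otimes_EV_E$ is irreducible, because $F$ embeds in $\C$ over $E$. Next, let $x=\sum w_i\otimes u_i$ be nonzero, with the $w_i$ linearly independent and $u_i\in F\otimes_EV_E$. Choose a compact open subgroup $K_1$ fixing all the $u_i$. By Burnside's theorem, $\xi(K_1)$ spans $\End_F(\xi)$. So the subrepresentation generated by $x$ contains $\xi\otimes u_i$ for every $i$, and is therefore the whole space. $\square$

\subsection{Lattices over the ring of integers}

{\it Proof of Theorem A}. Parts (1) and (2) are Theorems \ref{field} and \ref{conj}. For (3), take any nonzero $v\in V_E$, and put $L=\cO_E[G]v$.

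Let $\mathfrak p$ be a prime of $E$. Apply Theorem \ref{form} with $F=E_{\mathfrak p}$ and $\xi$ trivial. We obtain a linear form which is $\mathfrak p$-integral on $L$, and whose value at $v$ is a unit. Since $\mathfrak p$ is arbitrary,
\begin{equation}\label{line}
L\cap Ev=\cO_Ev.
\end{equation}
It suffices to treat subgroups $K$ which fix $v$. Choose linear coordinates $x_1,\ldots,x_m$ on $V_E^K$. By Burnside's theorem, $\cH_E(K)$ maps onto $\End_E(V_E^K)$. So there is an integer $a\neq0$ such that each operator $u\mapsto a\,x_i(u)v$ comes from $\cH_{\cO_E}(K)$. These operators preserve $L^K$. By (\ref{line}), every $x_i$ maps $L^K$ into $a^{-1}\cO_E$. Hence $L^K$ is finitely generated. $\square$

\section{Formal degrees}

\subsection{Hecke algebras of Coxeter groups}

Let $W$ and $q$ be as in Theorem C. Choose a generalized Cartan matrix with Weyl group $W$, and let $\mathcal G$ be the associated simply connected Kac--Moody group over $\F_q$, as in [Ti]. It acts on a pair of locally finite buildings $X_\pm$, with chamber stabilizers $B_\pm=TU_\pm$.

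Let $G$ be the closure of the image of $\mathcal G$ in $\Aut(X_+)$, and let $K$ be the stabilizer of the base chamber. The group $G$ is generated by compact subgroups, so it is unimodular. The Bruhat decomposition identifies $\cH_\C(K)$ with $\cH_q(W)$, where $T_w=1_{KwK}$. We normalize $\vol(K)=1$, so that $\vol(KwK)=q^{l(w)}$.

By the Birkhoff decomposition, the orbits of $U_-$ on the chambers of $X_+$ are indexed by $W$, and the stabilizers have order $q^{l(w)}$. Hence $U_-$ is a lattice in $G$ provided that
\begin{equation}\label{cov}
\sum_{w\in W}q^{-l(w)}<\infty.
\end{equation}
This is the construction of Carbone--Garland [CG] and R\'emy [Re]. The group $U_-$ acts faithfully on $X_-$ and fixes a chamber. So it is residually finite, and in particular sofic. Thus (\ref{cov}) implies that $G$ is sofic.

\medskip

\noindent {\it Proof of Theorem C}. Let $V$ be the irreducible smooth representation with $V^K=\rho$. Take $v\in V^K$ and a linear form $u$ on $V^K$ with $u(v)\neq0$. The function $g\mapsto u(e_Kgv)$ equals $q^{-l(w)}u(\rho(T_w)v)$ on $KwK$. So it is a nonzero element of $\ell^2(G/K)$, and it is killed by the annihilator of $v$. By Lemma \ref{ker}, $V$ is a discrete series. Summing (\ref{schur}) over an orthonormal basis of $V^K$ shows that $d(V)$ is the number $d(\rho)$ in (\ref{fd}).

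Each $\rho(T_s)$ is self-adjoint, with eigenvalues in $\{q,-1\}$. Hence $\|\rho(T_w)v\|\geq\|v\|$ for all $w$. So the existence of $\rho$ already forces (\ref{cov}), and Theorem A applies. This proves the first two assertions, and shows that $d(\rho^\sigma)=d(\rho)$ for all $\sigma$.

To prove that $d(\rho)$ is rational, we use Gyoja's generalized Poincar\'e series [Gy]. Put
$$
Z(X)=\sum_{w\in W}\tr\big(\rho(T_w)\rho(T_{w^{-1}})\big)X^{l(w)}\in E[[X]].
$$
This is a rational function, for the following reason. The matrices
$$
R(w)=\rho(T_w)\otimes{}^t\rho(T_{w^{-1}})
$$
satisfy $R(ww')=R(w)R(w')$ whenever the lengths add. For a set $J$ of simple reflections, let $P_J=\sum_{w\in W_J}R(w)X^{l(w)}$. If $W_J$ is finite, this is a polynomial. If $W_J$ is infinite, it has no longest element. Inclusion-exclusion over minimal coset representatives then gives
$$
\sum_{J'\subset J}(-1)^{|J'|}P_{J'}^{-1}=0.
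$$
By induction, every $P_J$ has entries in $E(X)$. So $Z(X)\in E(X)$.

For $\sigma\in\Aut(\C)$, the conjugate $Z^\sigma(X)$ is the series attached to $\rho^\sigma$. It has non-negative coefficients, and it converges at $X=1/q$ to $m^2/d(\rho^\sigma)$. By Abel's theorem, the rational function $Z^\sigma$ is regular at $1/q$, with this value. Therefore
$$
\sigma\Big(\frac{m^2}{d(\rho)}\Big)=\sigma(Z(1/q))=Z^\sigma(1/q)=\frac{m^2}{d(\rho^\sigma)}=\frac{m^2}{d(\rho)}.
$$
As $\sigma$ is arbitrary, $d(\rho)\in\Q$. $\square$

\subsection{An example with transcendental formal degree}

We use a metabelian group of the kind studied in [BCGM]. Let $0<\omega<1$. The sum of the reciprocals of the primes diverges, so there is a set of primes $\Sigma$ with $\prod_{p\in\Sigma}(1-1/p)=\omega$. Put
$$
A=\bigoplus_{p\in\Sigma}\F_p,\qquad K=\prod_{p\in\Sigma}\F_p^\times,\qquad G=A\rtimes K,
$$
with $A$ discrete and $K$ compact open. This group is unimodular and amenable, hence sofic.

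The Fourier transform identifies $\ell^2(G/K)$ with $L^2(\widehat A)$, and takes $e$ to the constant function $1$. The characters of $A$ which are nontrivial on every summand form a single $K$-orbit $\Omega$, of measure $\omega$. So $L^2(\Omega)$ is an irreducible subrepresentation, whose $K$-invariants are one-dimensional. Let $V$ be its smooth part. By (\ref{mass}),
$$
d(V)\vol(K)=\omega.
$$
If $\omega$ is transcendental, we get a discrete series which is defined over a number field, but whose formal degree is transcendental when $\vol(K)=1$.

\end{document}
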